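\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\def\calO{\mathcal O}\def\calZ{\mathcal Z}\def\calA{\mathcal A}\def\calB{\mathcal B}
\def\kk{\mathbf k}\def\hh{\hat h}
\def\Prep{\mathrm{Prep}}\def\Per{\mathrm{Per}}

\begin{document}

\begin{center}
{\Large\bf A dynamical Mordell--Lang property for moving orbits}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ and $g$ be rational functions of degree at least two with no common iterate, for instance finite Blaschke products. We prove that the equations $f^n(z)=g^m(z)$ have altogether only finitely many solutions of bounded degree. If the pair cannot be defined over $\overline\QQ$ and its preperiodic sets differ, then all but finitely many complex points satisfy at most one of these equations, and outside a fixed finite set an orbit of $f$ and an orbit of $g$ share at most three points.
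\end{abstract}

\section{Introduction}

Ghioca, Tucker and Zieve \cite{GTZ08,GTZ12} showed that two nonlinear polynomials have a common iterate as soon as an orbit of one meets an orbit of the other in an infinite set. Wang \cite{W} proved the same for finite endomorphisms of the unit disk, that is, for finite Blaschke products. Pakovich proved it for tame rational functions \cite{P23} and, very recently, for all rational functions of degree at least two \cite{P26}. These theorems concern one fixed pair of orbits. Here we let the initial points move, and we replace ``infinite'' by small absolute constants.

Let $f,g\in\CC(z)$ have degrees $d,e\ge2$. Write $\calO_f(x)=\{f^n(x):n\ge0\}$ and
\[
\calZ=\{z\in\PP^1(\CC): f^n(z)=g^m(z)\text{ for some }n,m\ge0,\ (n,m)\ne(0,0)\}.
\]

\begin{theorem}\label{A}
Let $K\subset\CC$ be a finitely generated field, let $f,g\in K(z)$ have no common iterate, and let $D\ge1$. Then $\calZ$ contains only finitely many points of degree at most $D$ over $K$. Moreover, there is a finite set $\Sigma$ such that $\calO_f(x)\cap\calO_g(y)$ has at most one point outside $\Sigma$, for all $x$ of degree at most $D$ over $K$ and all $y\in\PP^1(\CC)$.
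\end{theorem}

The theorems quoted above follow by taking $D=1$ and a single pair $(x,y)$.

Our second theorem has no restriction on the degree of the points. Call the pair $(f,g)$ \emph{transcendental} if no M\"obius transformation conjugates both maps into $\overline\QQ(z)$. Up to conjugacy, all but countably many pairs of rational functions, or of finite Blaschke products, are transcendental.

\begin{theorem}\label{B}
Let $(f,g)$ be a transcendental pair with $\Prep(f)\ne\Prep(g)$. There is a finite set $\Sigma\subset\PP^1(\CC)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $z\notin\Sigma$, the equation $f^n(z)=g^m(z)$ has at most one solution in positive integers $(n,m)$.
\item[(ii)] For all $x,y\in\PP^1(\CC)$, the set $\calO_f(x)\cap\calO_g(y)$ has at most three points outside $\Sigma$.
\end{enumerate}
\end{theorem}

The bound in (i) is optimal for every such pair, and the hypothesis on preperiodic points cannot be weakened to the absence of a common iterate; see the end of Section \ref{proofB}. A map is \emph{special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

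\begin{corollary}\label{C}
Let $(f,g)$ be a transcendental pair of non-special maps with no common iterate. Then $\#(\calO_f(x)\cap\calO_g(y))$ is bounded independently of $x\notin\Prep(f)$ and $y\in\PP^1(\CC)$.
\end{corollary}

Both theorems rest on the geometry of the curves $C_{n,m}:f^n(X)=g^m(Y)$ in $\PP^1\times\PP^1$. Call $(f,g)$ an \emph{affine pair} if both maps are special and have the same orbifold (see Section \ref{facts}).

\begin{theorem}\label{G}
There is an integer $k=k(d,e)$ with the following property. If $f$ and $g$ have no common iterate and are not an affine pair, then every component of $C_{k,k}$ has genus at least two, and the gonality $\gamma$ of any component of any $C_{n,m}$ satisfies
\[
\frac{\min(d^n,e^m)}{2(de)^k}\le\gamma\le\min(d^n,e^m).
\]
\end{theorem}

We expect Theorem \ref{B} to hold for pairs over $\overline\QQ$ too, but we do not prove this; for them we have Theorem \ref{A}. Our argument uses Vojta's height inequality for points of unbounded degree on a curve, which is a theorem over function fields and a conjecture over number fields. We also do not bound $\#\Sigma$ in terms of $d$ and $e$.

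The curves $C_{n,m}$ were used with Siegel's theorem in \cite{GTZ08,GTZ12} and with Faltings' theorem in \cite{W,P23,P26}. From Pakovich we borrow a degree bound \cite{P20} and the idea of comparing periodic points \cite{P26}. In \cite{P26} the orbits supply low genus components defined over one finitely generated field. We have no such orbits, and we obtain the field of definition from a rigidity property of backward orbits (Lemma \ref{rigid}). For Theorem \ref{B} we compare two estimates for the discriminant of a point of $\calZ$: a lower bound from Vojta's inequality and an upper bound from the Hodge index theorem. Related work includes \cite{DP} on gonality in dynamics, \cite{AMZ,DGK} on bounded height, and \cite{HT,Zh} on the system $f^n(z)=g^m(z)=c(z)$ with $c$ fixed. As in the last two papers we use equidistribution, although our points need not have small height.

Section \ref{facts} collects known results. The main lemma is proved in Section \ref{main}, Theorem \ref{G} in Section \ref{gon} and Theorem \ref{A} in Section \ref{proofA}. Section \ref{heights} contains the estimates for heights and discriminants, and Section \ref{proofB} the proofs of Theorem \ref{B} and Corollary \ref{C}.

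The sets of periodic and preperiodic points of $f$ are $\Per(f)$ and $\Prep(f)$, and $\deg_pf$ is the local degree at $p$. A point is exceptional if it has finitely many iterated preimages. Components are geometric, and their genus and gonality are those of their normalizations over $\CC$. Implied constants may depend on $f$, $g$ and the ground field.

\section{Facts from complex dynamics and Diophantine geometry}\label{facts}

The \emph{orbifold} of $f$ is the function $\nu_f\colon\PP^1\to\NN\cup\{\infty\}$ whose value at $p$ is the least common multiple of the numbers $\deg_qf^n$ with $n\ge0$ and $f^n(q)=p$. Put $\chi(\nu)=2-\sum_p(1-1/\nu(p))$.

\begin{theorem}[see \cite{DH,Mi}]\label{orb}
The following are equivalent: $f$ is special; some iterate of $f$ is special; $\chi(\nu_f)\ge0$; there is $\nu\colon\PP^1\to\NN\cup\{\infty\}$, equal to $1$ outside a finite set, with
\begin{equation}\label{cover}
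\nu(f(p))=\nu(p)\deg_pf\qquad\text{for all }p.
\end{equation}
In this case \eqref{cover} holds for $\nu=\nu_f$, and $f\circ\pi=\pi\circ\tilde f$ for a map $\tilde f(u)=\alpha u+a$ of a group $G$, with $\alpha\in\mathrm{End}(G)$. Here $G$ is $\mathbb G_m$ or an elliptic curve, and $\pi\colon G\to\{\nu_f<\infty\}$ is the quotient by a finite group $\Gamma$ of group automorphisms. The data $G,\Gamma,\pi$ depend only on $\nu_f$.
\end{theorem}

\begin{theorem}[Levin--Przytycki \cite{LP}, Yuan--Zhang \cite{YZ}, Ye \cite{Ye}]\label{Ye}
Let $f$ and $g$ be non-special. If $\Prep(f)=\Prep(g)$, then some iterates $f_1$ of $f$ and $g_1$ of $g$ satisfy $f_1\circ g_1=f_1^2$ and $g_1\circ f_1=g_1^2$. If $\Per(f)=\Per(g)$, then $f$ and $g$ have a common iterate.
\end{theorem}

We use heights $h\ge0$ on $\PP^1(\overline K)$ in two settings. If $K$ is finitely generated over $\QQ$, then $h$ is Moriwaki's height \cite{Mo}. It has the Northcott property: sets of bounded height and bounded degree are finite. If $K$ is the function field of a curve, then $h$ is the usual geometric height. In both settings $h\circ\varphi=(\deg\varphi)h+O(1)$ for each $\varphi\in\overline K(z)$. The canonical height $\hh_f$ is the unique function with $\hh_f=h+O(1)$ and $\hh_f\circ f=d\,\hh_f$. Thus
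\begin{equation}\label{hw}
w=f^n(z)=g^m(z)\quad\Longrightarrow\quad h(w)=d^n\hh_f(z)+O(1)=e^m\hh_g(z)+O(1).
\end{equation}

\begin{lemma}\label{easy}
In either setting let $f,g\in K(z)$ have no common iterate.
\begin{enumerate}
\item[(a)] If $z'=f^a(z)$ and $z=g^b(z')$ with $a,b\ge1$, then $z$ and $z'$ are algebraic over $K$ and have height $O(1)$.
\item[(b)] The points of $\calZ$ are algebraic over $K$. Along a sequence of solutions of $f^n(z)=g^m(z)$ with $(n,m)\neq(0,0)$ and $h(z)\to\infty$, we have $d^n/e^m\to1$ and $n,m\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) the point $z$ is fixed by $g^b\circ f^a$, and we have $\hh_f(z')\ge2\hh_f(z)$ and $\hh_g(z)\ge2\hh_g(z')$. Part (b) follows from \eqref{hw}, because each single equation has finitely many solutions.
\end{proof}

\begin{theorem}[Faltings \cite{Fa}, Frey \cite{Fr}]\label{Frey}
A geometrically irreducible curve over a finitely generated field $K\subset\CC$ whose gonality exceeds $2D$ has only finitely many points of degree at most $D$ over $K$.
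\end{theorem}

Frey works over number fields. His argument needs only the Mordell--Weil theorem and Faltings' theorem on subvarieties of abelian varieties, and both hold over finitely generated fields.

\begin{theorem}\label{units}
Let $U\subset\QQ^*$ be the group generated by $-1$ and finitely many primes.
\begin{enumerate}
\item[(a)] {\rm(Ridout \cite{Ri}, Corvaja--Zannier \cite{CZ})} All but finitely many pairs of multiplicatively independent integers $N,M\in U$ satisfy $|N-M|>H^{2/3}$ and $\gcd(N-1,M-1)<H^{1/3}$, where $H=\max(|N|,|M|)$.
\item[(b)] {\rm(Evertse--Gy\H ory--Stewart--Tijdeman \cite{EGST})} For $s\in\QQ\setminus\{0,1\}$ the equation $su+(1-s)v=1$ has finitely many solutions in $U^2$. For all but finitely many $s$ it has at most two.
\end{enumerate}
\end{theorem}

\section{The main lemma}\label{main}

Fix an algebraic closure of $\CC(t)$. An \emph{$f$-tower} is a sequence $(x_n)_{n\ge0}$ in it with $x_0=t$ and $f(x_{n+1})=x_n$. An algebraic extension of $\CC(t)$ has \emph{genus at most one} if all its finite subextensions do. Places are trivial on $\CC$. The ramification index of a place in an infinite extension is the supremum of its indices in the finite subextensions.

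Places $\xi$ of $\CC(x_0,x_1,\dots)$ correspond to backward orbits $(x_n(\xi))$ in $\PP^1$. A backward orbit is either periodic or, from some term on, consists of distinct non-periodic points.

The finiteness in part (a) below is due to Pakovich \cite[Theorem 3.4]{P20}. We include a proof, which also gives the statements on ramification.

\begin{lemma}\label{tower}
Let $(x_n)$ be an $f$-tower, let $\calA=\CC(x_0,x_1,\dots)$, and let $F\supset\calA$ have genus at most one.
\begin{enumerate}
\item[(a)] If $f$ is not special, then $F/\calA$ is finite, and it is unramified at every place $\xi$ for which $(x_n(\xi))$ is not periodic.
\item[(b)] If $f$ is special and $\nu_f(t(\xi))<\infty$, then the ramification index of $\xi$ in any finite subextension of $F/\CC(t)$ divides $\nu_f(t(\xi))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L\subset F$ be finite over $\CC(t)$, and let $L_n$ be the Galois closure of $L(x_n)/\CC(x_n)$. Since $L_{n+1}\subset L_n(x_{n+1})$, the degrees $[L_n:\CC(x_n)]$ do not increase. We consider only large $n$, for which they are constant. Then $L_{n+1}=L_n(x_{n+1})$ has degree $d$ over $L_n$, and the Galois groups are all isomorphic.

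The extension $L(x_n)/\CC(x_n)$ has bounded degree and genus at most one, so it has boundedly many branch points. Hence the genus of $L_n$ is bounded. As $[L_{n+1}:L_n]\ge2$, that genus is at most one. So if $\nu_n(p)$ is the ramification index of $L_n$ over $x_n=p$, then $\nu_n>1$ at no more than four points. Abhyankar's lemma gives
\begin{equation}\label{abh}
\nu_{n+j}(q)=\frac{\nu_n(p)}{\gcd(\nu_n(p),\deg_qf^j)},\qquad p=f^j(q).
\end{equation}
Since $d^3>4$, every point with $\nu_n>1$ is a critical value of $f^3$.

(a) A non-periodic backward orbit eventually avoids the critical values of $f^3$. This proves the statement on ramification. For the finiteness it suffices to show that $[L_n:\CC(x_n)]\le\max(60,4d)$ for every $L$.

There are finitely many possibilities for the function $\nu_n$. Choose $n<n'$ with $\nu_n=\nu_{n'}=\nu$, and put $\varphi=f^{n'-n}$. If $L_n$ has genus one, then $L_{n'}/L_n$ is unramified and $\varphi$ satisfies \eqref{cover}, which is excluded. So all $L_n$ have genus zero. Suppose that the Galois group has order greater than $\max(60,4d)$. Then it is cyclic or dihedral, and the nontrivial values of each $\nu_n$ are $(\ell,\ell)$ or $(2,2,\ell)$, with a fixed $\ell>2d$. By \eqref{abh}, the $f$-preimages of a point with $\nu_n=\ell$ have $\nu_{n+1}>2$, hence $\nu_{n+1}=\ell$. So $\{\nu=\ell\}$ is totally invariant under $\varphi$.

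In the cyclic case $\varphi$ is therefore conjugate to a power map. In the dihedral case we may take $\varphi$ to be a polynomial, of degree $N$ say. Let $a,b$ be the points with $\nu=2$. By \eqref{abh}, the points of $\varphi^{-1}\{a,b\}$ other than $a,b$ have even multiplicity, so this set has at most $N+1$ elements. It has at least $N+1$ elements, because $\deg\varphi'=N-1$. Equality means that $a,b$ are simple preimages, the other preimages are double, and there are no further finite critical points. Thus $\varphi$ satisfies \eqref{cover} once $\ell$ is replaced by $\infty$. In both cases $f$ is special, a contradiction.

(b) If $\nu_f(p)<\infty$ then $\nu_n(p)$ divides $\nu_f(p)$. Indeed, otherwise \eqref{abh} gives $\nu_{n+j}>1$ on all of $f^{-j}(p)$, a set of at least $d^j/\nu_f(p)$ points. Put $p_n=x_n(\xi)$. The index of $\xi$ in $L/\CC(t)$ divides $\nu_n(p_n)\deg_{p_n}f^n$, which divides $\nu_f(p_n)\deg_{p_n}f^n=\nu_f(p_0)$.
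\end{proof}

\begin{lemma}\label{rigid}
If $g$ is not special, then a field of genus at most one contains at most one $g$-tower.
\end{lemma}
\begin{proof}
Let $F$ be such a field, and let $(y_m)$ and $(y'_m)$ be $g$-towers in $F$. By Lemma \ref{tower}, $F$ is finite over $\calB=\CC(y_0,y_1,\dots)$ and over $\CC(y_0',y_1',\dots)$. Put $y_{-i}=y'_{-i}=g^i(t)$ for $i\ge0$. Let $P$ be the union of the orbits of the critical values of $g$.

A \emph{path} is a non-periodic sequence $\eta=(p_i)_{i\in\ZZ}$ in $\PP^1$ with $g(p_{i+1})=p_i$. Its \emph{weights}
\[
\rho_i(\eta)=\prod_{j>i}\deg_{p_j}g
\]
are finite, and $\rho_i=1$ if $p_i\notin P$. A place $\xi$ of $F$ gives two sequences $\eta(\xi)=(y_i(\xi))$ and $\eta'(\xi)=(y'_i(\xi))$. If $\eta(\xi)$ is a path, then by Lemma \ref{tower}(a) the ramification index of $\xi$ over $\CC(y_i)$ is $\rho_i(\eta(\xi))$. The same holds for $\eta'(\xi)$ and $\CC(y_i')$.

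Call two paths \emph{equivalent} if their $p_i$ and $\rho_i$ agree for all sufficiently negative $i$. Call $\xi$ \emph{ordinary} if both $\eta(\xi)$ and $\eta'(\xi)$ are paths. These two paths are then equivalent, since $y_i=y_i'$ for $i\le0$. A periodic sequence is determined by $p_0$, so only finitely many places over a given value of $t$ fail to be ordinary.

\medskip\noindent\emph{Case (i): either $g$ has a critical point $c$ with infinite orbit, or $P$ is finite and $g$ has a periodic non-exceptional critical point $c$.}

Choose a path $(p_i)$ through $c$, and let $W$ be its equivalence class. We claim that for all large $j$, the $j$-th terms of the paths in $W$ form a finite set $S$ which avoids $P$ and $\Per(g)$.

Suppose first that $c$ has infinite orbit. For each critical point $c'$ there is at most one index $j(c')$ with $g^{j(c')-i}(c')=p_i$ for all sufficiently negative $i$. Take $j$ larger than all these indices. A path in $W$ has some weight greater than one, so it passes through a critical point $c'$, necessarily at the index $j(c')$. Hence $S$ is finite. If $g^r(c')\in S$ with $c'$ critical, then $j(c')=j+r$, which is impossible. Clearly $S$ has no periodic point.

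Suppose next that $c$ is periodic. For $\eta\in W$ let $l(\eta)$ be the last index at which $\eta$ lies on the cycle of $c$. For very negative $i$, the weight $\rho_i(\eta)$ is the product of $\rho_{l(\eta)}(\eta)$ and of the local degrees along the cycle from index $i+1$ to $l(\eta)$. The first factor is bounded, since the remaining terms of $\eta$ are distinct. The second at least doubles when $l(\eta)$ grows by one period. So $l(\eta)$ is bounded above and below on $W$. Therefore $S$ is finite, and for large $j$ its points need many steps to reach the cycle. As $P$ is finite, the claim follows.

Since $S\cap P=\emptyset$, every path with $j$-th term in $S$ has $\rho_j=1$ and belongs to $W$. By shifting indices, for each $m$ the paths with $m$-th term in $S$ form one equivalence class. So for ordinary $\xi$,
\[
y_m(\xi)\in S\iff y_m'(\xi)\in S.
\]
The infinite extensions $F/\CC(y_m)$ and $F/\CC(y_m')$ are unramified over $S$. Hence a place of $\CC(y_m,y'_m)$ at which $y_m$ or $y'_m$ lies in $S$ has infinitely many extensions to $F$, and one of them is ordinary. It follows that $y_m^*S=y_m'^*S$ as divisors of $\CC(y_m,y_m')$.

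Increasing $j$ gives the same equality for $S'=g^{-a}(S)$ and $S''=g^{-2a}(S)$. As $S$ has no periodic point, we can fix $a$ so that $S,S',S''$ are pairwise disjoint. Let $v\in\CC(z)$ have divisor $e^aS-S'$. Then $v(y_m)=c_mv(y'_m)$ with $c_m\in\CC^*$. Evaluating at a place over $S''$ shows that $c_m$ takes finitely many values. So the curves $R_m\subset\PP^1\times\PP^1$ with generic points $(y_m,y'_m)$ are finite in number.

Let $R$ occur for infinitely many $m\geq 0$, and write $R=R_m=R_{m'}$ with $m'\ge2m$. Applying $(g,g)^{m'-m}$ gives $R_{2m-m'}=R_m$, so $R$ is the diagonal. Thus $y_m=y'_m$ for infinitely many $m$, and hence for all $m$.

\medskip\noindent\emph{Case (ii): $P$ is finite and every periodic critical point is exceptional.}

There are two paths with the same $p_0$ and different $\rho_0$. Otherwise, let $\nu(p)$ be the value of $\rho_0$ on the paths with $p_0=p$, and let $\nu=\infty$ at exceptional points. Then $g$ satisfies \eqref{cover} and is special.

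After applying an iterate of $g$, we may assume that this common term $p_0=q$ is periodic. Its cycle contains no critical point. Let $(q_m)$ be the periodic backward orbit of $q$, and choose a place $\xi$ of $F$ with $y_m(\xi)=q_m$ for all $m$.

Suppose that $\eta'(\xi)$ is a path. Choose $j\geq 0$ such that $p=y'_j(\xi)$ is neither periodic nor in $P$. All places of $F$ with $y'_j=p$ have the same ramification index $\deg_pg^j$ over $\CC(t)$. Let $m$ be a multiple of the period of $q$, so large that $[\CC(y_m,y'_j):\CC(y_m)]=[\calB(y'_j):\calB]$. Then $\calB$ and $\CC(y_m,y'_j)$ are linearly disjoint over $\CC(y_m)$. So every path with $m$-th term $q$ is $\eta(\xi_1)$ for some place $\xi_1$ of $F$ which agrees with $\xi$ on $\CC(y_m,y'_j)$. Every such path therefore has $\rho_m=\rho_0=\deg_pg^j$. Shifting our two paths by $m$ gives a contradiction.

Hence $\eta'(\xi)$ is periodic, and $y'_m(\xi)=q_m=y_m(\xi)$ for all $m$. Since $g^m$ is injective near $q_m$ and $g^m(y_m)=g^m(y'_m)$, we get $y_m=y'_m$.
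\end{proof}

\begin{mainlemma}\label{ML}
If $C_{k,k}$ has a component of genus at most one for every $k$, then $f$ and $g$ have a common iterate or form an affine pair.
\end{mainlemma}
\begin{proof}
The map $(f,g)$ sends such a component of $C_{k+1,k+1}$ onto such a component of $C_{k,k}$. By K\"onig's lemma there is a compatible sequence of them. It gives an $f$-tower $(x_n)$ and a $g$-tower $(y_m)$ which together generate a field $F$ of genus at most one.

Suppose that one of the maps, say $f$, is special. Lemma \ref{tower}(b), applied to the fields $\CC(y_m)$, gives $\nu_g\le\nu_f$. So $\chi(\nu_g)\ge0$ and $g$ is special. By symmetry $\nu_f=\nu_g$.

Now let both maps be non-special. By Lemma \ref{tower}(a), $F=\calA(y_r)$ for some $r$, where $\calA=\CC(x_0,x_1,\dots)$. Let $p\in\Per(f)$. Choose a finitely generated field $K$ over which $f,g,p$ are defined, and such that the minimal polynomial of $y_r$ over $\calA$ has coefficients in $\calA_K=K(x_0,x_1,\dots)$. Every $\sigma\in\mathrm{Aut}(\CC/K)$ extends to an automorphism of $F$ fixing $y_r$ and all $x_n$. The field fixed by all these automorphisms is $\calA_K(y_r)$. Since $(\sigma y_m)$ is a $g$-tower in $F$, Lemma \ref{rigid} gives $\sigma y_m=y_m$. Hence $y_m\in\calA_K(y_r)$ for all $m$.

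We finish as in \cite{P26}. Take a place $\xi$ of $F$ for which $(x_n(\xi))$ is the periodic backward orbit of $p$. Its residue field on $\calA_K$ is $K$, so all $y_m(\xi)$ are defined over one finite extension of $K$. Also $\hh_g(y_m(\xi))=e^{-m}\hh_g(p)$ is bounded. By the Northcott property the backward orbit $(y_m(\xi))$ takes finitely many values, so $p\in\Per(g)$. By symmetry $\Per(f)=\Per(g)$, and Theorem \ref{Ye} applies.
\end{proof}

\section{Gonality of the fiber products}\label{gon}

\begin{proof}[Proof of Theorem \ref{G}]
In the variety of pairs of degrees $(d,e)$, let $V_k$ be the set where all components of $C_{k,k}$ have genus at least two. These sets increase with $k$. They are constructible: over the generic point of any subvariety, the components and their normalizations are defined over a finite extension, and they spread out. The affine pairs form a countable union of constructible sets, by \eqref{cover}, and so do the pairs with a common iterate. By Main Lemma \ref{ML} all these sets together cover the variety. A countable cover of a complex variety by constructible sets has a finite subcover, by Noetherian induction. This gives $k=k(d,e)$.

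Let $C$ be the normalization of a component of $C_{n,m}$. The functions $X$ and $Y$ on $C$ have degrees at most $e^m$ and $d^n$, which gives the upper bound. The lower bound is trivial unless $n,m\ge k$. In that case let $N$ be the degree of $f^n(X)=g^m(Y)$ on $C$. The curve $C$ covers a component of $C_{k,k}$ with degree at least $N/(de)^k$, so its genus is at least $N/(de)^k$.

Let $u$ be a function of degree $\gamma$ on $C$. For general $\lambda\in\CC$ the function field of $C$ is $\CC(u,X+\lambda Y)$. By Castelnuovo's inequality the genus is at most $\gamma\deg(X+\lambda Y)$. Therefore
\[
\frac N{(de)^k}\le\gamma\Big(\frac N{d^n}+\frac N{e^m}\Big)\le\frac{2\gamma N}{\min(d^n,e^m)}.\qedhere
\]
\end{proof}

Affine pairs will be treated by means of the following description.

\begin{lemma}\label{affine}
Let $(f,g)$ be an affine pair with no common iterate. Then either $\calZ\subset\Prep(f)=\Prep(g)$, or after a simultaneous conjugation
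\begin{equation}\label{mono}
f(z)=z^\alpha,\qquad g(z)=\theta(z/\theta)^\beta,
\end{equation}
where $\alpha=\pm d$, $\beta=\pm e$ and $\theta\in\CC^*$ is not a root of unity.
\end{lemma}
\begin{proof}
Lift the maps to $\tilde f(u)=\alpha u+a$ and $\tilde g(u)=\beta u+b$ as in Theorem \ref{orb}. Suppose that $\Gamma$ contains some $\omega\ne1$. Then $\tilde f\circ\omega=\omega'\circ\tilde f$ for some $\omega'\in\Gamma$, and comparing linear parts gives $\omega'=\omega$. So $(\omega-1)a=0$ and $a$ is torsion. The same holds for $b$. If $\Gamma$ is trivial then $G=\mathbb G_m$, and rescaling brings the maps to the shape \eqref{mono}, possibly with $\theta$ a root of unity.

It remains to treat the case where $a$ and $b$ are torsion. Both preperiodic sets then consist of $\pi(G_{\rm tors})$ and the complement of $\pi(G)$. If $\pi(u)\in\calZ$, then $u$ is a zero of some $\tilde f^n-\omega\tilde g^m$ with $\omega\in\Gamma$ and $(n,m)\ne(0,0)$. This map is an endomorphism plus a torsion point. It is not identically zero, since $f^n\neq g^m$. So the endomorphism is nonzero and $u$ is torsion.
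\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

We may replace $K$ by a finite extension. Suppose that $\calZ$ contains a sequence of distinct points $z$ of degree at most $D$, with $f^n(z)=g^m(z)$. Then $h(z)\to\infty$, and $n,m\to\infty$ by Lemma \ref{easy}.

\medskip\noindent\emph{Case (i): the pair is not affine.} By Theorem \ref{G} there is $j$ such that all components of $C_{j,j}$ have gonality greater than $2D$. We may assume that they are defined over $K$. The points $(f^{n-j}(z),g^{m-j}(z))$ of $C_{j,j}$ have degree at most $D$, and their heights tend to infinity. This contradicts Theorem \ref{Frey}.

\medskip\noindent\emph{Case (ii): the pair is affine.} Preperiodic points have bounded height, so by Lemma \ref{affine} we may assume \eqref{mono}, with $\theta\in K$ and $z\ne0,\infty$. Putting $N=\alpha^n$ and $M=\beta^m$, we get
\begin{equation}\label{NM}
z^{N-M}=\theta^{1-M}.
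\end{equation}
In particular $N\ne M$. The group $K^*$ is free abelian modulo torsion, so there is a homomorphism $v\colon K^*\to\ZZ$ with $v(\theta)>0$. Take the norm of \eqref{NM} from $K(z)$ to $K$ and apply $v$. We find that
\[
r=\frac{q(1-M)}{N-M}\in\ZZ,\qquad\text{where }q=D!\,v(\theta).
\]
The number $z^q\theta^{-r}$ is a root of unity of bounded degree over $K$, so each value of $r$ occurs for finitely many $z$. Thus $|r|\to\infty$ and $N/M\to1$. As $N\ne M$, this forces $d$ and $e$ to be multiplicatively independent. But $N-M$ divides $q(M-1)$, hence also $q(N-1)$. So $|N-M|\le q\gcd(N-1,M-1)$, contrary to Theorem \ref{units}(a).

\medskip
This proves the first assertion. Let $\Sigma$ consist of the points of degree at most $D$ which lie in $\calZ$ or satisfy the height bound of Lemma \ref{easy}(a). It is finite. Let $z\ne z'$ lie in $\calO_f(x)\cap\calO_g(y)$, say with $z'=f^a(z)$. Then $z'=g^b(z)$ or $z=g^b(z')$ for some $b\ge1$, and in both cases $z\in\Sigma$. \qed

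\section{Results on heights and discriminants}\label{heights}

In this section $(f,g)$ is a transcendental pair which is not affine, and $\Prep(f)\ne\Prep(g)$. In particular there is no common iterate. Let $k$ be as in Theorem \ref{G}.

Conjugate the pair so that $0,1,\infty\in\Prep(f)$. Let $t_1,\dots,t_s$ be a transcendence basis of its field of definition; then $s\ge1$. Let $\kk\subset\CC$ be the algebraic closure of $\QQ(t_2,\dots,t_s)$. The maps $f,g$ and all components of $C_{k,k}$ are defined over the function field $K\subset\CC$ of a smooth projective curve $B$ over $\kk$. No M\"obius transformation conjugates both maps into $\kk(z)$. Indeed, it would send $0,1,\infty$ into $\PP^1(\kk)$, so it would be defined over $\kk$, and so would $f$ and $g$.

For an algebraic point $z$ of a curve over $K$, let $B_z$ be the smooth projective curve with function field $K(z)$. Put
\[
\deg z=[K(z):K],\qquad \delta(z)=3+\frac{2\,\mathrm{genus}(B_z)-2}{\deg z}\ge1.
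\]
This is the logarithmic discriminant, shifted to be positive. By the Riemann--Hurwitz formula, $K(z')\subset K(z)$ implies $\delta(z')\le\delta(z)$. For $z\in\PP^1(\overline K)$, the height $h(z)$ is the degree of the map $z\colon B_z\to\PP^1_\kk$ divided by $\deg z$.

\begin{theorem}[Vojta {\cite[Theorem 0.2]{Vo}}; see also \cite{Tan}]\label{Vojta}
Let $C$ be a smooth projective curve of genus at least two over $K$, and let $\varphi\colon C\to\PP^1$ be a morphism. Then $h(\varphi(Q))\ll_{C,\varphi}\delta(Q)$ for all $Q\in C(\overline K)$, with no restriction on $\deg Q$.
\end{theorem}

\begin{theorem}[Baker \cite{Ba}]\label{Baker}
If $f$ is not conjugate over $\overline K$ to an element of $\kk(z)$, then $\hh_f$ vanishes exactly on $\Prep(f)$.
\end{theorem}

A sequence of points is \emph{generic} if it takes each value finitely often. It is \emph{$f$-small} if $\hh_f\to0$ along it. A \emph{dynamical height} is a function $(\hh_\varphi\circ\psi)/\deg\psi$, where $\varphi,\psi\in K(z)$, $\deg\varphi\ge2$ and $\deg\psi\ge1$.

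\begin{theorem}[Faber \cite{Fab}, Gubler \cite{Gu}]\label{equi}
Two dynamical heights which tend to zero along the same generic sequence are equal.
\end{theorem}

This is the usual consequence of the equidistribution theorem proved in those papers. Both heights come from semipositive adelic metrics on $\calO(1)$ of self-intersection zero. Their measures agree at every place, so the heights differ by a constant, which must be zero.

\begin{lemma}\label{differ}
We have $\hh_f\ne\hh_g$. Hence no generic sequence is both $f$-small and $g$-small.
\end{lemma}
\begin{proof}
Suppose that $\hh_f=\hh_g$. If $\sigma f\sigma^{-1}\in\kk(z)$ for a M\"obius transformation $\sigma$, then the zero set of $\hh_f$ is $\sigma^{-1}\PP^1(\kk)$. The map $g$ preserves this set, so $\sigma g\sigma^{-1}\in\kk(z)$ too, which we have excluded. Thus Theorem \ref{Baker} applies to $f$, and likewise to $g$. It gives $\Prep(f)=\Prep(g)$, a contradiction.
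\end{proof}

\begin{lemma}\label{disc}
For nonconstant $\varphi\in K(z)$ and all $z\in\PP^1(\overline K)$,
\[
\delta(z)\le2\deg z\cdot\frac{h(\varphi(z))}{\deg\varphi}+O_\varphi(1).
\]
\end{lemma}
\begin{proof}
Blow up $B\times\PP^1$ to get a smooth surface $X$ on which $\varphi$ is a morphism to $\PP^1_\kk$. Let $\Phi$ be the class of a fiber of this morphism, let $Z$ be the closure of $z$ in $X$, and put $D=\deg z$. Then $\Phi^2=0$ and $Z\cdot\Phi=Dh(\varphi(z))$. The class $Z-(D/\deg\varphi)\Phi$ is orthogonal to the fibers of $X\to B$. By the Hodge index theorem its square is at most zero, that is,
\[
Z^2\le 2D^2h(\varphi(z))/\deg\varphi.
\]
The canonical class $\omega_X$ is the class of a fixed vertical divisor minus twice the pullback of $\calO(1)$ from the second factor. That pullback is nef and $Z$ is horizontal, so $\omega_X\cdot Z\le O_\varphi(D)$. The lemma follows from the adjunction inequality $2\,\mathrm{genus}(B_z)-2\le Z^2+\omega_X\cdot Z$.
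\end{proof}

\begin{proposition}\label{bounded}
Let $w=f^n(z)=g^m(z)$ with $(n,m)\ne(0,0)$. Then $\deg z\le d^n+e^m$, and $h(w)\ll\delta(z)$ if $n,m\ge k$. Moreover, $h$ is bounded on $\calZ$.
\end{proposition}
\begin{proof}
Iterate homogeneous lifts of $f$ and $g$. The equation $f^n=g^m$ becomes a nonzero binary form over $K$ of degree $d^n+e^m$, whose coefficient vector has height $O(d^n+e^m)$. By Gauss's lemma this height is the sum of the heights of the roots. The conjugates of $z$ are among the roots, so
\[
\deg z\le d^n+e^m,\qquad \deg z\cdot h(z)\ll d^n+e^m.
\]
Lemma \ref{disc} with $\varphi$ the identity now gives $\delta(z)\ll d^n+e^m$.

Let $n,m\ge k$. The point $Q=(f^{n-k}(z),g^{m-k}(z))$ of $C_{k,k}$ is defined over $K(z)$. Unless it is one of the finitely many singular points, it lifts over $K(z)$ to the normalization of a component. Theorem \ref{Vojta}, applied to the function $f^k(X)$, gives $h(w)\ll\delta(Q)\le\delta(z)$. For singular $Q$ the height $h(w)$ is bounded, so the estimate holds as well.

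Finally, suppose that $h(z)\to\infty$ along a sequence in $\calZ$. By Lemma \ref{easy} we have $n,m\to\infty$ and $d^n/e^m\to1$. Then \eqref{hw} gives $d^n\hh_f(z)\ll\delta(z)\ll d^n$, a contradiction.
\end{proof}

The next proposition is the key to the sharp bound. From now on we omit the index of a sequence.

\begin{proposition}\label{key}
Fix $a\ge1$. Let $z$ and $w$ be generic sequences in $\PP^1(\overline K)$ with $w=f^a(z)$ throughout, or with $z=f^a(w)$ throughout. Suppose that $z$ is $g$-small. Then, apart from finitely many terms, $\hh_f(w)$ and $\hh_g(w)$ are bounded away from zero and $w\notin\calZ$. The same holds with $f$ and $g$ exchanged.
\end{proposition}
\begin{proof}
If a subsequence of $w$ is $f$-small, then so is the corresponding subsequence of $z$, contrary to Lemma \ref{differ}. If a subsequence of $w$ is $g$-small, then Theorem \ref{equi} gives $\hh_g\circ f^a=d^a\hh_g$. This forces $\hh_g=\hh_f$, again contrary to Lemma \ref{differ}. So $\hh_f(w)$ and $\hh_g(w)$ are eventually bounded away from zero. They are also bounded above, because $h(z)$ is.

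Suppose that $w'=f^n(w)=g^m(w)$ with $(n,m)\ne(0,0)$ along a subsequence. Since $w$ is generic, $n+m\to\infty$. By \eqref{hw}, the numbers $h(w')$, $d^n$ and $e^m$ have the same order of magnitude and tend to infinity. Proposition \ref{bounded} gives
\begin{equation}\label{lower}
\deg w\le d^n+e^m\ll h(w')\ll\delta(w),
\end{equation}
and in particular $\delta(w)\to\infty$.

Fix $j\geq 1$. If $w=f^a(z)$, apply Lemma \ref{disc} to $z$ and $g^j$, and use $\delta(w)\le\delta(z)$ and $\deg z\le d^a\deg w$. If $z=f^a(w)$, apply it to $w$ and $g^j\circ f^a$. In both cases
\[
\delta(w)\le2d^a\deg w\cdot\big(\hh_g(z)+c\,e^{-j}\big)+O_j(1),
\]
where $c=\sup|h-\hh_g|$. Take $j$ large. By \eqref{lower} and $\hh_g(z)\to0$, the first term on the right is eventually at most $\delta(w)/2$. So $\delta(w)$ is bounded, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{proofB}

For $z\in\calO_f(x)\cap\calO_g(y)$, let $n(z)$ and $m(z)$ be the least indices with $z=f^{n(z)}(x)=g^{m(z)}(y)$. They define two total orders on the intersection, the $f$-order and the $g$-order.

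\medskip\noindent\emph{Part (i) for a pair which is not affine.} We use the setting of Section \ref{heights}. Suppose that there is a sequence of distinct points $z$, each with two solutions:
\[
w=f^n(z)=g^m(z),\qquad w'=f^{n'}(z)=g^{m'}(z).
\]
After passing to a subsequence, each of $n,m,n',m'$ is constant or tends to infinity, and the signs of $n'-n$ and $m'-m$ are constant. We claim:

\begin{quote}
$(*)$ If $h(w)$ is bounded, then $w$ is generic, and eventually $w\notin\calZ$ and $\hh_f(w),\hh_g(w)$ are bounded away from zero. The same holds for $w'$.
\end{quote}

Indeed, $n$ and $m$ are not both constant, since the points $z$ are distinct. They do not both tend to infinity, by \eqref{hw} and Lemma \ref{differ}. If, say, $n$ is constant and $m\to\infty$, then $z$ is $g$-small and Proposition \ref{key} applies with $a=n$.

If $n\le n'$ and $m\le m'$, then $w\in\calZ$. So $h(w)$ is bounded by Proposition \ref{bounded}, and this contradicts $(*)$. Up to exchanging the two solutions, the only other case is $n<n'$ and $m>m'$. Then $w'=f^a(w)$ and $w=g^b(w')$ with $a,b\ge1$, and both heights are bounded by Lemma \ref{easy}. By $(*)$, the numbers $\hh_f(w)=d^{-a}\hh_f(w')$ and $\hh_g(w')=e^{-b}\hh_g(w)$ are bounded away from zero. So $a$ and $b$ are bounded, and $w$ is fixed by one of finitely many maps $g^b\circ f^a$. This is impossible, as $w$ is generic.

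\medskip\noindent\emph{Part (ii) for a pair which is not affine.} If no finite $\Sigma$ works, there is a sequence of pairwise disjoint quadruples, each contained in some $\calO_f(x)\cap\calO_g(y)$. Label the four points. Pass to a subsequence on which all differences $n(z)-n(z')$ and $m(z)-m(z')$ have constant sign and are constant or tend to $\pm\infty$.

A point which is not last in both orders either lies in $\calZ$ or is covered by Lemma \ref{easy}(a). It is therefore algebraic over $K$ and has bounded height. Let $T$ be the set of such points of the quadruple, so that $\#T\ge3$.

Call $z,z'$ \emph{$f$-close} if $n(z)-n(z')$ is constant, and define \emph{$g$-close} in the same way. Let $T_f$ consist of the points of $T$ which are $f$-close to the last point of $T$ in the $f$-order, and define $T_g$ similarly. The points of $T\setminus T_f$ are $f$-small, and those of $T\setminus T_g$ are $g$-small. By Lemma \ref{differ}, $T=T_f\cup T_g$.

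Two points of $T_f\setminus T_g$ would be $f$-close and both $g$-small, contrary to Proposition \ref{key}. So $\#(T_f\setminus T_g)\le1$, and likewise $\#(T_g\setminus T_f)\le1$. If two distinct points were both $f$-close and $g$-close, then one of them would satisfy a fixed equation $f^a(z)=g^b(z)$ or $g^b(f^a(z))=z$. This is impossible because the quadruples are disjoint. So $\#(T_f\cap T_g)\le1$.

Hence $\#T=3$, and there are points $w\in T_f\cap T_g$ and $z\in T_f\setminus T_g$. The fourth point follows $w$ in both orders, so $w\in\calZ$. But $z$ is $g$-small and $f$-close to $w$. This contradicts Proposition \ref{key}.

\medskip\noindent\emph{Affine pairs.} By Lemma \ref{affine} we may assume \eqref{mono}. Put $0$ and $\infty$ into $\Sigma$, and let $U$ be generated by $-1$ and the primes dividing $de$. Write $[z]$ for the class of $z$ in the $\QQ$-vector space $\CC^*/\text{torsion}$.

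Let $(a,b)$ be either a solution of $f^a(z)=g^b(z)$ in positive integers, or the pair $(n(z')-n(z),\,m(z')-m(z))$ attached to two distinct common points $z,z'\in\CC^*$ of two orbits. In both cases $a,b\ne0$. With $N=\alpha^a$ and $M=\beta^b$ we have
\[
N[z]-[\theta]=M([z]-[\theta]).
\]
As $[\theta]\ne0$ and $N,M\ne1$, it follows that $[z]=s[\theta]$ with $s\in\QQ\setminus\{0,1\}$, and that $sN+(1-s)M=1$.

Suppose that $z$ has two solutions, or is one of three common points. Then $su+(1-s)v=1$ has three solutions in $U^2$, counting $(1,1)$. By Theorem \ref{units}(b) there are finitely many possibilities for $s$, and then for $(a,b)$. Each pair $(a,b)$ arises from finitely many $z$. Adding these points to $\Sigma$ proves (i) and (ii). \qed

\begin{proof}[Proof of Corollary \ref{C}]
By Theorem \ref{B}(ii) we may assume that $\Prep(f)=\Prep(g)$. An orbit of $f$ is a union of $r$ orbits of $f^r$, and likewise for $g$. So by Theorem \ref{Ye} we may assume that $f\circ g=f^2$ and $g\circ f=g^2$. Then $f\circ g^m=f^{m+1}$ and $g^m=g\circ f^{m-1}$ for $m\ge1$.

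Let $z$ be the first common point in the $f$-order, and let $z'=f^n(z)$ be another. If $z=g^m(z')$, then $f(z)=f^{m+n+1}(z)$, which is impossible as $z\notin\Prep(f)$. So $z'=g^m(z)$. Then $f^{n+1}(z)=f^{m+1}(z)$, and hence $n=m$. Thus $z'=f(u)=g(u)$ with $u=f^{n-1}(z)$. Since $f\ne g$, there are at most $d+e$ such points $z'$.
\end{proof}

The number one in Theorem \ref{B}(i) cannot be lowered. Let $z_0$ be a point of the Julia set of $f$ at which $g,g^2,g^3$ take distinct values; this excludes finitely many points. By Montel's theorem, every neighborhood of $z_0$ contains a solution of some equation $f^n(z)=g^m(z)$ with $n\ge1$ and $1\le m\le3$. So infinitely many points have a solution. The pairs $\{z,g^m(z)\}$ obtained in this way also show that the best constant in (ii) is two or three.

Finally, take $f(z)=z^2+c$ with $c$ transcendental, and $g=-f$. Then $g^m=-f^m$, so there is no common iterate. Let $p$ be a finite fixed point of $f$. Each of the infinitely many points $z$ with $f^n(z)=-p$ for some $n\ge1$ satisfies $f^n(z)=g^m(z)$ for all $m>n$. So Theorem \ref{B} needs the hypothesis $\Prep(f)\neq\Prep(g)$.

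\end{document}
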